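# Distinct distances on a plane algebraic curve: beyond the exponent 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a real plane algebraic curve containing no line and no circle. We prove that any $n$ points of $C$ determine $\Omega(n^{3/2+\varepsilon})$ distinct distances, where $\varepsilon>0$ depends only on $C$.

## 1. Introduction

Consider $n$ points on a plane algebraic curve of degree $d$ that contains no line or circle. Charalambides [Ch] proved that they determine $\Omega_d(n^{5/4})$ distinct distances. Pach and de Zeeuw [PZ] improved this to $\Omega_d(n^{4/3})$. The best previous bound is $\Omega_d(n^{3/2})$, due to Solymosi and Zahl [SZ]. Their exponent $3/2$ is also the best known in the general Elekes–Rónyai problem; see [Po]. We improve it for every curve.

**Theorem.** *Let $C\subset\mathbb R^2$ be an algebraic curve containing no line and no circle. There are $\varepsilon_C,c_C>0$ such that any $n\ge2$ points of $C$ determine at least $c_C\,n^{3/2+\varepsilon_C}$ distinct distances.*

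The proof gives no numerical value for $\varepsilon_C$. Our constants depend on the curve, whereas those in [PZ, SZ] depend only on its degree. We do not improve the bound for distances between two different curves.

The main new ingredient is Proposition 3.1. It says that a set with $n^{3/2+o(1)}$ distances admits no substantial additive relation between points and distances, in any abelian group. We apply it to reductions of the set at the absolute values of its field of definition. This rules out branches at infinity that resemble a line or a circle. For the remaining curves, it forces all points to have nearly the same poles, and a determinant then violates the product formula.

The use of proximate pairs comes from [SZ]. From OpenAI's power saving for unit distances [OA] we take the division into bounded and unbounded heights, and the idea of predicting neighbourhoods in a nearly extremal incidence graph. We prove the form of prediction that we need in Section 4. The final determinant argument follows the tradition of Runge, Bombieri–Pila and Corvaja–Zannier.

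## 2. Set-up

Put $z=x+iy$ and $w=x-iy$. The squared distance is
$$f(a,b)=(z_a-z_b)(w_a-w_b).$$

Suppose the theorem fails. Then there is a sequence of sets $A\subset C$, with $n=|A|\to\infty$, such that $D=f(A\times A)$ satisfies
$$|D|\le Ln^{3/2},\qquad \log n\le L=n^{o(1)}.$$
We suppress the index and take all limits and asymptotic statements along a nonprincipal ultrafilter. *Fixed* means independent of the index, and implied constants are fixed.

A subset of $A$ is *large* if it has $n^{1-o(1)}$ elements. A large subset satisfies the same hypotheses, with its own $n,D,L$. So each result below applies to large subsets too.

Keeping a positive proportion of $A$, we may assume that $C$ is irreducible over $\mathbb C$, and that $A$ lies on a nonsingular arc that is the graph of an analytic semialgebraic function. We identify this arc with an interval, which orders $A$.

**Lemma 2.1.** *Fix $d$, and choose $m_i$ disjoint compact intervals on the $i$th axis of $\mathbb R^d$. A closed semialgebraic set $V$ of bounded complexity and empty interior meets $O(m_1\cdots m_d\sum_i1/m_i)$ of the resulting boxes.*

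*Proof.* Separate the boxes by a grid with no vertex on $V$. If a grid cell meets $V$, take a minimal face that meets $V$. Its relative interior contains a connected component of the intersection of $V$ with the flat spanned by that face. Each flat gives $O(1)$ components, and the stated quantity bounds the number of grid flats of positive dimension. ∎

Let $f_1,f_2$ be the partial derivatives of $f$. Where $f_1f_2\ne0$, use $b$ and $c=f(a,b)$ as local coordinates, and put
$$\Lambda(b,c)=\log|f_2|,\qquad \kappa=\partial_b\partial_c\Lambda .$$
Then $\kappa$ is a rational function on $C\times C$, and it is not identically zero. Otherwise $f_2$ would locally be a function of $b$ times a function of $c$. Integration would give
$$\Xi(f(a,b))=\alpha(a)+\beta(b)\tag{1}$$
with strictly monotone real functions. Arithmetic progressions would then give two $m$-point subsets of $C$ with $O(m)$ distances between them. But there are always $\Omega(m^{4/3})$ such distances [PZ, Theorem 1.2, with $C_1=C_2$].

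An identity (1) on a complex open set, with $\Xi$ nonconstant and holomorphic, also implies $\kappa=0$. So it is impossible too.

Call a compact box $I\times J$ *good* if $f_1,f_2,\kappa$ do not vanish on it. Cut $A$ into about $B/\delta$ consecutive equal parts, with $B$ a sufficiently large constant. Lemma 2.1 gives:

$(\ast)$ If $G\subset A^2$ has at least $\delta n^2$ pairs, where $\delta\ge n^{-1/2}$, then some good box contains $\gg\delta^3n^2$ of them.

In a good box, for $q=(a,a')\in I^2$ with $a\ne a'$, define
$$\gamma_q=\{(b,b')\in J^2:f(a,b)=f(a',b')\}.$$
The next lemma is essentially the argument of [SZ].

**Lemma 2.2.** *In a good box the following hold.*

(a) *Two distinct arcs $\gamma_q$ meet at most once, and transversally. Any points $P$ and arcs $Q$ have $O((|P||Q|)^{2/3}+|P|+|Q|)$ incidences.*

(b) *Let $G\subset X^2$ lie in the box, where $X\subset A$. Fix $j\ge2$ and suppose $|G|\ge2j|f(G)|$. Then $G$ contains $\gg|G|$ disjoint runs of $j$ pairs such that, on each run, $f$ is constant and each coordinate varies by $O(|X||f(G)|/|G|)$ in rank within $X$.*

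(c) *Every $G\subset X^2$ in the box satisfies $|G|\ll(|X|^2|f(G)|)^{4/7}+|f(G)|$.*

*Proof.* (a) The set $\gamma_q$ is parametrised by $c\in f(a,J)\cap f(a',J)$. It is an increasing analytic graph over a possibly degenerate interval, and it lies on one side of the diagonal. The logarithm of its slope is $\Lambda(b,c)-\Lambda(b',c)$.

If $\gamma_q$ and $\gamma_{\tilde q}$ meet, then $a\ne\tilde a$. At a common point, the difference of the logarithms of their slopes is the oriented integral of $\kappa$ over $[b',b]\times[\tilde c,c]$. This rectangle lies in the image of the box, by monotonicity. The integral is nonzero, and its sign depends only on $q,\tilde q$. So there is at most one common point. The incidence bound is the Szemerédi–Trotter theorem for such arcs [Sz].

(b) Each level set of $f$ in $G$ is a monotone chain. Cut the chains into consecutive runs of length $j$. There are at least $|G|/(2j)$ runs, and their rank variations sum to at most $2|X||f(G)|$. Apply Markov's inequality.

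(c) Use (b) with $j=2$. The runs give $\gg|G|$ incidences among $O(|X|^2|f(G)|/|G|)$ points and arcs. Apply (a). ∎

## 3. Additive relations

We regard $G\subset A^2$ as a bipartite graph. An *additive relation* on $G$ consists of maps $\phi,\psi$ on $A$ and $\chi$ on $D$, with values in an abelian group, such that
$$\phi(a)+\psi(b)=\chi(f(a,b))\qquad\text{for all }(a,b)\in G.$$

**Proposition 3.1.** *There is an absolute constant $B$ such that, for any additive relation on a graph with at least $\delta n^2$ edges, some fibre of $\phi$ contains at least $(\delta/L)^Bn$ left endpoints of edges.*

*Proof.* Put $R=L/\delta$ and $K=\sqrt n$. We may assume $R\le n^{1/100}$. Write $X\lessapprox Y$ for $X\le R^{O(1)}Y$, with an absolute exponent. Let $S\le K$ be a positive integer such that every fibre of $\phi$ contains at most $n/S$ left endpoints. It suffices to prove $S\lessapprox1$.

By $(\ast)$ and dyadic pigeonholing, we may assume that $|G|\gtrapprox n^2$, that $G$ lies in a good box $I\times J$, and that all fibres of $\chi$ meeting $f(G)$ have size in $(T/2,T]$. Let $N$ be the number of these fibres, so $NT\le2|D|$. Some $b$ has $\gtrapprox n$ neighbours, so $N\gtrapprox S$. Orient $I$ and $J$ so that $f$ increases in both variables.

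Cut each of these $N$ fibres into *cells* of $s=\lceil n/S\rceil$ consecutive elements. The last cell of a fibre may be shorter.

**Step 1: rows and columns are spread among the cells.** A *group* is the set of edges $(a,b)$ with a given $b$ and with $f(a,b)$ in a given cell. Suppose that the groups of size at least $u\ge2$ contain $E\ge|G|/4$ edges. We claim that $u\lessapprox K/S$.

These groups contain at least $E/2$ pairs of consecutive edges $(a,b),(a',b)$. Write $c,c'$ for the two values of $f$. We have $\phi(a)=\phi(a')$. Measure the gap from $a$ to $a'$ by rank in their $\phi$-fibre, and the gap from $c$ to $c'$ by rank in their cell. The first gaps sum to at most $n^2$, and the second to at most $Es/u$.

So there are $\gtrapprox n^2$ triples $(a,a',b)$ with first gap $\lessapprox1$ and second gap $O(s/u)$. They involve $\lessapprox n$ pairs $(a,a')$ and $O(|D|s/u)$ pairs $(c,c')$.

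If two different triples $(a,a',b)$ and $(\tilde a,\tilde a',\tilde b)$ have the same $(c,c')$, then $(b,\tilde b)$ lies on the two distinct arcs $\gamma_{(a,\tilde a)}$ and $\gamma_{(a',\tilde a')}$. So there are $\lessapprox n^2$ such coincidences. Cauchy–Schwarz gives $|D|s/u\gtrapprox n^2$, which proves the claim.

The same argument applies with $a$ and $b$ exchanged, since two points lie on at most one arc. After deleting at most half the edges, we therefore have:

$(\dagger)$ For each vertex and each cell, $\lessapprox K/S$ edges at that vertex have their value in that cell.

**Step 2: sliding a rectangle.** Extend $f|_{I\times J}$ to $\mathbb R^2$ by
$$\hat f(x,y)=f(\bar x,\bar y)+(x-\bar x)+(y-\bar y),$$
where $\bar x,\bar y$ are the nearest points of $I,J$. This function is continuous and semialgebraic of bounded complexity, and it is an increasing bijection in each variable.

Given $\mathbf c=(c,c_1,c_0)$ and $y$, solve successively
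$$\hat f(x,y)=c,\qquad \hat f(x_0,y)=c_1,\qquad \hat f(x_0,y_0)=c_0,$$
and put $F(\mathbf c,y)=\hat f(x,y_0)$. Then $F$ is continuous, semialgebraic of bounded complexity, and strictly increasing in $c$.

Lemma 2.2(b) gives a set $G_1\subset G$ of $\gtrapprox n^2$ edges $(a,b)$, each with a different partner $(a',b')\in G$ of the same value. Both rank differences are at most $k$, where $K\le k\lessapprox K$. By Cauchy–Schwarz there are $\gtrapprox n^4$ rectangles $(a,a_0,b,b_0)$ with all four edges in $G_1$. For each, put
$$\mathbf c=(f(a,b),f(a_0,b),f(a_0,b_0)).$$
Then $F(\mathbf c,b)=f(a,b_0)$. This value lies in the fibre of $\chi$ over $\chi(c)-\chi(c_1)+\chi(c_0)$, which we call the *fourth fibre*.

We claim that, for at least half of the rectangles, at most $s'\lessapprox s$ elements of the fourth fibre lie between $F(\mathbf c,b)$ and $F(\mathbf c,b')$.

This is clear if $T\le s$. Otherwise each fibre has at most $m=\lceil T/s\rceil$ cells, and $Nm\ll|D|/s\lessapprox KS$. Since $N\gtrapprox S$, we get
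$$m\lessapprox K.\tag{2}$$

Choose two families of $O(K)$ disjoint intervals, called windows, each containing at most $2k$ points of $A$, so that each pair $b,b'$ lies in a window. Consider boxes in $\mathbb R^4$ that are products of the convex hulls of three cells and a window. Assign to each rectangle a box containing $(\mathbf c,b)$ and $(\mathbf c,b')$. Choosing $b,a,a_0,b_0$ in this order and using $(\dagger)$, we see that each box receives $\lessapprox K(K/S)^3$ rectangles.

Fix the first three fibres. They determine the fourth. Let the *weight* of a box be the number of cells of the fourth fibre whose least element lies in the interval $F(\text{box})$. Apply Lemma 2.1 to the corresponding level sets of $F$, of which there are at most $m$. By (2), the total weight is
$$O\bigl(m(m^3+m^2K)\bigr)\lessapprox m^3K.$$
Now sum over the $N^3$ triples of fibres. The total weight of the boxes, counted once for each assigned rectangle, is
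$$\lessapprox (Nm)^3K\cdot K(K/S)^3\lessapprox n^4.$$
So half of the rectangles have boxes of weight $\lessapprox1$. This proves the claim.

**Step 3: splitting the incidence problem.** Fix $(a_0,b_0)$ for which the conclusion of Step 2 holds for $\gtrapprox n^2$ edges $(a,b)$. Each such edge gives an incidence between $p=(b,b')$ and $q=(a,a')$. The sets $P,Q$ of pairs that occur have size $\lessapprox K^3$, and $(a,b_0)\in G$ for each $q\in Q$.

By construction, $F(\mathbf c,b')=\hat f(a',\theta(p))$, where the real number $\theta(p)$ depends only on $p$. Call $p\in P$ and $q\in Q$ *compatible* if

- $\psi(b')-\psi(b)=\phi(a)-\phi(a')$, and
- at most $s'$ elements of the $\chi$-fibre of $f(a,b_0)$ lie between $f(a,b_0)$ and $\hat f(a',\theta(p))$.

All the incidences just found are compatible.

Given $p$ and $a'$, the first condition determines $\phi(a)$, and hence the fibre of $f(a,b_0)$. The second confines $f(a,b_0)$ to $\lessapprox1$ cells. By $(\dagger)$, each $p$ is compatible with $\lessapprox K^3/S$ elements of $Q$.

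Order $P$ by grouping equal values of $\psi(b')-\psi(b)$ together, and sorting by $\theta(p)$ within each group. The points compatible with a given $q$ form an interval in this order. Cut $P$ into $S$ consecutive segments $P_i$ of size $\lessapprox K^3/S$. Let $Q_i$ be the set of $q$ compatible with some point of $P_i$. An interval contains the first point of every segment that it meets, with at most one exception. Hence $\sum_i|Q_i|\lessapprox K^3$. Lemma 2.2(a) and Hölder's inequality give
$$K^4\lessapprox\sum_i\left((|P_i||Q_i|)^{2/3}+|P_i|+|Q_i|\right)\lessapprox K^4S^{-1/3}+K^3.$$
Since $S\le K$, this gives $S\lessapprox1$. ∎

**Corollary 3.2.** *Fix $\eta>0$. Let $G_\omega$ be a random graph with an additive relation $(\phi_\omega,\psi_\omega,\chi_\omega)$ and with $\mathbb E|G_\omega|\ge\eta n^2$. Then there are $a_0\in A$ and a large set $A'$ with the following property. For each $a\in A'$, with probability at least $\eta'$, both $a$ and $a_0$ are left endpoints in $G_\omega$ and $\phi_\omega(a)=\phi_\omega(a_0)$. Here $\eta'>0$ depends only on $\eta$.*

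*Proof.* Call this probability $\pi(a,a_0)$. Take $l=\lceil\log L\rceil$ independent samples. The intersection of their graphs carries the product relation, and its density $\delta$ satisfies $\mathbb E\delta\ge\eta^l$. Proposition 3.1 and Jensen's inequality give
$$\mathbb E_{a,a_0}\pi(a,a_0)^l\ge\mathbb E(\delta/L)^{2B}\ge(\eta/e)^{2Bl}.$$
Put $\eta'=\frac12(\eta/e)^{2B}$. Then $\pi\ge\eta'$ for a proportion at least $(\eta')^l=n^{-o(1)}$ of the pairs. Choose $a_0$ by averaging. ∎

## 4. Prediction

**Proposition 4.1.** *Fix $\eta>0$ and $M$. Colour $A$ randomly with colours $0,1,\dots,M$, according to any distribution in which each point has a nonzero colour with probability at least $\eta$. Then there are $a,a',b,b'\in A$ with $f(a,b)\ne f(a',b')$ such that the following event has probability at least $\eta^2/4$:*

*The points $b,b'$ have nonzero colours, and some $\tilde b,\tilde b'\in A$ with the same respective colours satisfy $f(a,\tilde b)=f(a',\tilde b')$.*

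*Proof.* Take a good box containing $\gg n^2$ pairs, and apply Lemma 2.2(b) with $j=\lceil2/\eta\rceil$. By Cauchy–Schwarz, each run contains two pairs whose second coordinates both have nonzero colours with probability at least $\eta^2/2$. This gives $\gg n^2$ incidences among $N=O(Ln^{3/2})$ points $p=(b,b')$ and arcs $q$, where every point has this property.

Put $m=\lfloor\sqrt n/L^2\rfloor$ and $t=\lceil\sqrt L\rceil$. Polynomial partitioning [GK] gives a curve $Z$ of degree at most $m$ whose complement has $O(m^2)$ cells, each containing $O(N/m^2)$ points. An arc not contained in $Z$ meets $Z$ in $O(m)$ points and meets $O(m)$ cells. Each point lies on at most $m$ nondegenerate arcs contained in $Z$, because their tangents are distinct.

Discard the incidences on $Z$, and those for which the arc has fewer than $t$ points in the cell. This loses $O(tmN)=o(n^2)$ incidences. Some cell retains $\gg n$ incidences. Its point set $P_0$ has size $k\le n^{1/2+o(1)}$. Two points lie on at most one arc, so Cauchy–Schwarz shows that these incidences involve a set $Q_0$ of $\gg n^2/k^2\ge n^{1-o(1)}$ arcs.

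For each $q\in Q_0$ keep a set $N(q)\subset P_0$ of exactly $t$ incident points. With $d_0=|Q_0|/(2k)$, repeatedly delete points of degree below $d_0$, together with their arcs. At least half the arcs survive. Keep the names $P_0,Q_0$ for what remains. Every point now has degree at least $|P_0|/B_0$, for an integer $B_0=n^{o(1)}$.

Let $\Phi(p)$ be the indicator vector of the pair of colours of $p$. It is a unit vector in the Hilbert space of random vectors in $\mathbb R^{(M+1)^2}$. Let $T\Phi(q)$ be the average of $\Phi$ over $N(q)$. We claim that, for every fixed $\xi>0$, there are distinct $q,\tilde q$ with
$$\|T\Phi(q)-T\Phi(\tilde q)\|\le\xi.\tag{3}$$

Give $Q_0$ the uniform measure and $P_0$ the degree measure. The two-step random walk $W=T^*T$ equals $t^{-1}\mathrm{Id}+U$, where the entries of $U$ lie in $[0,B_0/|P_0|]$. So, for $i\ge1$, the entries of
$$W^i-t^{-i}\mathrm{Id}=\sum_{r=0}^{i-1}t^{-r}W^{i-1-r}U$$
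lie in $[0,2B_0/|P_0|]$. Hence
$$TW^i\Phi(q)=\sum_px_p\Phi(p)+O(1/t),\qquad 0\le x_p\le\frac{2B_0}{|P_0|},\quad\sum_px_p\le1.$$

Fix an integer $r$. Take $2B_0r$ independent uniform samples from $P_0$, using the same samples for all $q$ and $i$. For given $q,i$, accept a sample $p$ with probability $x_p|P_0|/(2B_0)$. The sum of the accepted vectors, divided by $r$, has mean $\sum x_p\Phi(p)$ and variance at most $1/r$. With probability at least $1-1/r$, at most $r^2$ samples are accepted. Given the samples, there are only $n^{o(1)}$ sums of that length.

The spectrum of $W$ lies in $[0,1]$, so
$$\|T(\mathrm{Id}-W)^j\Phi\|^2\le\max_{0\le x\le1}x(1-x)^{2j}\le\frac1{2j+1}.$$
Thus $T\Phi$ is close in mean square to a fixed linear combination of $TW\Phi,\dots,TW^j\Phi$. Choose first $j$ and then $r$ sufficiently large. For some choice of samples, half of the vectors $T\Phi(q)$ lie within $\xi/2$ of a list of $n^{o(1)}$ vectors. This proves (3).

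Take $\xi=\eta^2/(8(M+1))$. For a random colouring and a uniform $p\in N(\tilde q)$, the probability that the colour pair of $p$ does not occur in $N(q)$ is at most $\eta^2/8$. At most one point of $N(\tilde q)$ lies on $\gamma_q$. So this probability is at most $\eta^2/4$ for some $p\notin\gamma_q$. The pairs $q=(a,a')$ and $p=(b,b')$ have the required property. ∎

## 5. Heights

Let $\mathbf k\subset\mathbb C$ be the algebraic closure of the field generated by the coefficients of $C$. Its elements are *constants*. Fixed rational functions are always defined over $\mathbf k$. For each index choose a finitely generated field $\mathbf F\subset\mathbb C$ containing the coordinates of $A$, so that each constant eventually belongs to $\mathbf F$.

There is a measure space $(\mathcal V,\mu)$ of absolute values on $\mathbf F$, called places, such that
$$\int\log|x|_v\,d\mu=0\qquad(x\in\mathbf F^\times).$$
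The archimedean places come from embeddings into $\mathbb C$ and have total measure $1$. Each fixed constant has bounded height $\operatorname{ht}(x)=\int\log^+|x|_v\,d\mu$.

We recall the standard construction, as used for Moriwaki's heights [Mo]. On $\mathbb Q(t_1,\dots,t_s)$ take:

- evaluations at generic points of the unit torus, with Haar measure;
- the $p$-adic Gauss norms, each with mass $1$;
- $e^{-\operatorname{ord}_P}$ for each nonconstant primitive irreducible $P\in\mathbb Z[t_1,\dots,t_s]$, up to sign, with mass equal to its logarithmic Mahler measure.

Unique factorisation gives the product formula. On a finite extension, divide each mass in proportion to local degrees. Start the list $t_i$ with a fixed transcendence basis of $\mathbf k$. This keeps the heights of fixed constants bounded.

We write $e_v$ for any fixed finite sum of terms $\log^+|x|_v$ with $x$ constant. Thus $\int e_v\,d\mu=O(1)$.

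Let $\tilde C$ be the smooth projective model of $C$, and let $\mathcal B$ be the set of poles of $z$ or $w$. Weil's decomposition theorem [La, Chapter 10] gives functions $\lambda_{\beta,v}(a)\ge0$, for $\beta\in\tilde C(\mathbf k)$, such that
$$\log|g(a)|_v=-\sum_\beta\operatorname{ord}_\beta(g)\lambda_{\beta,v}(a)+O(e_v),\qquad
\min(\lambda_{\beta,v},\lambda_{\beta',v})=O(e_v)\tag{4}$$
for each fixed $g\ne0$ and fixed $\beta\ne\beta'$. We delete from $A$ the zeros and poles of the finitely many functions that we use.

Put $\lambda_v(a)=\log\max(1,|z_a|_v,|w_a|_v)$ and $\operatorname{ht}(a)=\int\lambda_v(a)\,d\mu$. For $\beta\in\mathcal B$, take a function whose only pole is $\beta$ and which vanishes on the rest of $\mathcal B$. The product formula and (4) give
$$\operatorname{ht}(a)\ll1+\int\lambda_{\beta,v}(a)\,d\mu.\tag{5}$$

For generic $b$, the function $f(\cdot,b)$ has a pole at every point of $\mathcal B$. So $z_a$ and $w_a$ satisfy monic equations whose coefficients are polynomials in $f(a,b)$ over the function field of $b$. Bounding the roots gives
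$$\lambda_v(a)\le B_1\max\bigl(\log^+|f(a,b)|_v,\ \lambda'_v(b)\bigr),\qquad
\int\lambda'_v(b)\,d\mu\ll1+\operatorname{ht}(b),\tag{6}$$
for a constant $B_1$ and nonnegative functions $\lambda'_v$.

The map $\phi(a)=\lfloor\log(1+\operatorname{ht}(a))\rfloor$ has a large fibre. Otherwise, for a positive proportion of the pairs, $\phi(a)-\phi(b)$ exceeds any given constant. For these pairs, (6) gives
$$\phi(a)=\lfloor\log(1+\operatorname{ht}(f(a,b)))\rfloor+O(1).$$
Fixing the bounded error gives an additive relation with $\psi=0$. Proposition 3.1 then gives a large fibre after all.

Pass to this fibre. We now have $h\le1+\operatorname{ht}(a)\le3h$ for all $a\in A$, with some $h\ge1$.

Given a function $\ell_v\ge0$ with $\int\ell\,d\mu\asymp h$, let $\nu$ be the probability measure proportional to $\ell\mu$. A *disc of size $\rho$* at $v$ is an $|\cdot|_v$-disc of radius $\rho^{\ell_v}$.

**Lemma 5.1.** *For each fixed $\eta>0$ there is a fixed $\rho>0$ such that the following is impossible, for any fixed $M$ and any large $A'\subset A$. One can choose at each place $M$ products of two discs of size $\rho$ so that, for every $a\in A'$, their union contains $(z_a,w_a)$ with $\nu$-probability at least $\eta$.*

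*Proof.* Colour each point by a product containing it, or by $0$ if there is none. Proposition 4.1 gives a nonzero number $X=f(a,b)-f(a',b')$. At every place,
$$\log|X|_v\le O\bigl(e_v+\lambda_v(a)+\lambda_v(a')+\lambda_v(b)+\lambda_v(b')\bigr).$$
On a set of $\nu$-measure at least $\eta^2/4$, we can write
$$X=[f(a,b)-f(a,\tilde b)]-[f(a',b')-f(a',\tilde b')],$$
and the bound improves by the additional term $\ell_v\log\rho$. The product formula gives
$$0\le\frac{\eta^2}{4}\log\rho\int\ell\,d\mu+O(h).$$
This is false for small $\rho$. ∎

If $h$ is bounded, let $\ell$ be the indicator of the archimedean places. Each point lies in a fixed bounded region of $\mathbb C^2$ with probability at least $1/2$. Compactness then contradicts Lemma 5.1. **Hence $h\to\infty$.**

**Lemma 5.2.** *Fix a sufficiently small $\epsilon>0$. After passing to a large subset, there is $\ell\ge0$ with $\int\ell\,d\mu\asymp_\epsilon h$ and*
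$$\int(\lambda_v(a)-\ell_v)^+\,d\mu\le\epsilon h\qquad(a\in A).\tag{7}$$

*Proof.* Start with $\ell=0$. If half of the points satisfy (7), keep them and stop. Otherwise keep the points that violate it. In $\mathcal V\times(0,\infty)$, with the product of $\mu$ and Lebesgue measure, put
$$\Phi(a)=\{\ell_v<\tau<\lambda_v(a)\},\quad
\Psi(c)=\{\tau<B_1\log^+|c|_v\},\quad
\Psi'(b)=\{\tau<B_1\lambda'_v(b)\}.$$
These sets have measure $O(h)$, and $\Phi(a)$ has measure at least $\epsilon h$. By (6), $\Phi(a)\subset\Psi(f(a,b))\cup\Psi'(b)$.

Suppose that, for half of the pairs, $\Psi'(b)$ covers half of $\Phi(a)$. Fix a $b$ that works for half of the points $a$. Keep these points, and replace $\ell$ by $\max(\ell,B_1\lambda'(b))$.

Otherwise $\Psi(f(a,b))$ covers half of $\Phi(a)$ for half of the pairs. We use Broder's min-hashing. Sample an infinite independent sequence from the normalised measure on the union of all our sets. Let $\phi(a)$ and $\chi(c)$ be the first indices at which it enters $\Phi(a)$ and $\Psi(c)$, with value $0$ if it never does. For two sets, the probability that the indices agree is the measure of the intersection divided by that of the union. Corollary 3.2, with $\psi=0$, gives $a_0$ and a large set of $a$ for which $\Phi(a)\cap\Phi(a_0)$ has measure $\gg_\epsilon h$. Keep these points, and replace $\ell$ by $\max(\ell,\lambda(a_0))$.

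In both cases the left side of (7) decreases by $\gg_\epsilon h$ for each remaining point, while $\int\ell\,d\mu$ increases by $O(h)$. So the process stops after $O_\epsilon(1)$ steps. Finally, (7) implies $\int\ell\,d\mu\gg h$. ∎

From now on $\epsilon$ is fixed and sufficiently small in terms of $C$, and $\ell,\nu$ come from Lemma 5.2.

## 6. Limit valuations

We pass to ultraproducts of our probability spaces, with $\nu$ on places and the uniform measure on $A$. An *internal* set is an ultraproduct of measurable sets. Its Loeb measure is the limit of their measures. We use three standard facts [Cu]:

- a set of positive measure contains an internal set of positive measure;
- Fubini's theorem holds;
- countably many internal conditions that are finitely satisfiable are simultaneously satisfiable (*saturation*).

For a fixed nonzero constant $x$, the $\nu$-mean of $|\log|x|_v|/\ell_v$ is $O(1/h)$. There are only countably many constants. So, after discarding an internal null set of places,
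$$\|x\|_v=\lim|x|_v^{1/\ell_v}\in[0,\infty]$$
is ultrametric and equals $1$ on nonzero constants. Write $x\sim y$ if $\|x/y-1\|_v<1$. By Markov's inequality, $0<\|g(a)\|_v<\infty$ almost surely for each fixed $g\ne0$. We usually omit $v$.

Say that $a$ is *near* $\beta$ if $\lim\lambda_{\beta,v}(a)/\ell_v>0$. By (4), this means that $\|g(a)\|<1$ for all fixed $g$ vanishing at $\beta$. Also, $\|g(a)\|\ne1$ exactly when $a$ is near a zero or pole of $g$. By (5) and (7),
$$\Pr(a\text{ is near }\beta)>0\qquad\text{for every }\beta\in\mathcal B.\tag{8}$$

**Lemma 6.1.** *Let $G\subset\mathcal V\times A^2$ be internal of measure at least $\eta>0$. Let $g,g'$ be fixed nonzero functions.*

(a) *Suppose that, for each $v,c$, the values $g(a)+g'(b)$ on the edges of $G_v$ with $f(a,b)=c$ lie in two $|\cdot|_v$-discs of radius $r_v$. Then there are $a_0$ and a large set $A'$ such that each $a\in A'$, with probability $\gg_\eta1$, is a left endpoint in $G_v$ and satisfies $|g(a)-g(a_0)|_v\le2r_v$.*

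(b) *If instead the values $g(a)g'(b)$ lie in at most two $\sim$-classes for each $v,c$, the same conclusion holds with $g(a)\sim g(a_0)$.*

*Proof.* (a) At a nonarchimedean place, reduce modulo $\{|x|_v\le r_v\}$. At an archimedean place, round to $r_v\mathbb Z[i]$. For each $c$, the sum of the two resulting labels takes $O(1)$ values. Keep the most frequent value, and apply Corollary 3.2.

(b) By saturation, there is a fixed $\theta<1$ such that any three of the values include two whose ratio is within $r_v=\theta^{\ell_v}$ of $1$. At nonarchimedean places, reduce modulo the multiplicative group $\{|x-1|_v\le r_v\}$. At archimedean places $r_v\to0$, and we round the principal logarithms. Conclude as in (a). ∎

Call an internal set $X\subset\mathcal V\times A$ *flat* if there are a fixed integer $j$ and an internal function $v\mapsto\sigma_v\ne0$ such that any $j$ distinct points of any section $X_v$ include two with
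$$z_a-z_b\sim\sigma_v(w_a-w_b).$$

**Lemma 6.2.** *Every flat set is null.*

*Proof.* Suppose not. Shrink $X$ so that, on it, $z_a$ and $w_a$ lie in discs of a fixed size $\rho_0$ about $0$. Shrink $A$ so that each $a$ belongs to $X_v$ with probability at least a fixed $\eta>0$.

By saturation, there is a fixed $\theta<1$ such that any $j$ points of $X_v$ include a pair with
$$\left|\frac{(z_a-z_b)^2}{\sigma_vf(a,b)}-1\right|_v\le\theta^{2\ell_v}.$$

Let $Y\subset X$ be internal of measure at least $\xi>0$, and suppose that $z(Y_v)$ lies in one disc of fixed size $\rho$ at each place. By Turán's theorem, the pairs in $Y_v$ satisfying the last inequality have total measure $\gg_\xi1$. For given $v$ and $f(a,b)$, taking square roots shows that their differences $z_a-z_b$ lie in two discs of size $\theta^2\rho+o(1)$. Lemma 6.1(a) gives a large subset and one disc of size $\theta\rho$ at each place. Each remaining $a$, with probability $\gg_\xi1$, belongs to $Y_v$ and has $z_a$ in this disc.

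We deduce the following by induction on $i$. For each fixed $\xi>0$, after passing to a large subset, there are $O(1)$ discs of size $\theta^i\rho_0$ at each place such that
$$\nu\{v:a\in X_v,\ z_a\text{ is uncovered}\}\le\xi\qquad\text{for every }a.$$

For the inductive step, take $M$ old discs with error $\xi/2$, and begin with no new discs. Consider the event that $a\in X_v$ and $z_a$ lies in an old disc but in no new disc. If half of the points have probability at most $\xi/2$ of this event, keep them and stop. Otherwise one of the $M$ old discs accounts for a set $Y$ of measure at least $\xi/(4M)$. The preceding paragraph supplies a new disc that reduces this probability by a fixed amount for every remaining point. So the process stops after boundedly many steps.

The same argument applies to $w$. Taking $\xi=\eta/4$ and $i$ sufficiently large contradicts Lemma 5.1. ∎

We next compute chords. Let $u$ be a fixed local parameter at $\beta$. Write a fixed nonconstant function as $g=g_0+u^kH$, with $g_0$ constant, $k\ne0$, and $H(\beta)=\alpha\in\mathbf k^\times$. For distinct $a,b$ near $\beta$,
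$$g(a)-g(b)\sim\alpha(u_a^k-u_b^k),\tag{9}$$
unless $u_a\sim\zeta u_b$ for some $\zeta\ne1$ with $\zeta^k=1$. Indeed, with $r=u_a/u_b$,
$$\frac{g(a)-g(b)}{u_a^k-u_b^k}=H(a)+\frac{u_b(r-1)}{r^k-1}\cdot\frac{H(a)-H(b)}{u_a-u_b}.$$
The last quotient is regular at $(\beta,\beta)$, so it has norm at most $1$. Outside the excluded case, the quotient before it has norm at most $\max(\|u_a\|,\|u_b\|)<1$.

At $\beta$, put $z^*=z-z(\beta)$ if $z(\beta)$ is finite, and $z^*=z$ otherwise. Define $w^*$ in the same way. Let $k_\beta,k'_\beta$ be their orders at $\beta$. Both are nonzero.

**Lemma 6.3.** *Let $g$ be a fixed nonconstant function.*

(a) *For every internal function $v\mapsto\gamma_v$, the event that $\|g(a)\|\ne1$ and $g(a)\sim\gamma_v$ is null.*

(b) *Almost surely, $\|g(a)-g(b)\|=\max(\|g(a)\|,\|g(b)\|)$, unless both norms equal $1$.*

(c) *The hypothesis of Lemma 6.1(b) cannot hold if $\|g(a)\|\ne1$ throughout $G$.*

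*Proof.* (a) Otherwise, on an internal set of positive measure, $a$ is near one zero or pole $\beta$ of $g$ and $g(a)\sim\gamma_v$. Choose a point $b_v$ in each nonempty section. Then $u_a\sim\zeta u_{b_v}$ for one of finitely many roots of unity $\zeta$. Restrict to one $\zeta$. By (9), every chord has
$$\frac{z_a-z_b}{w_a-w_b}\sim\alpha_0(\zeta u_{b_v})^{k_\beta-k'_\beta}$$
for a nonzero constant $\alpha_0$. This contradicts Lemma 6.2.

Part (b) follows from (a) and Fubini's theorem. Part (c) follows from Lemma 6.1(b), together with (a) for the resulting large subset. ∎

**Lemma 6.4.** *For every $\beta\in\mathcal B$, we have $k'_\beta\ne\pm k_\beta$.*

*Proof.* Suppose $k'_\beta=k_\beta=k$. Any $|k|+1$ points near $\beta$ include a pair to which (9) applies, for both $z$ and $w$. By (8), we get a flat set of positive measure, which is impossible.

Suppose $k'_\beta=-k_\beta$. By symmetry, assume that $z$ has a pole at $\beta$. Then $\alpha=(zw^*)(\beta)$ is finite and nonzero. For $a,b$ near $\beta$, put $r=z_a/z_b$. We have
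$$f(a,b)/\alpha=(1-r^{-1})(1+\delta_a)+(1-r)(1+\delta_b),\qquad\|\delta_a\|,\|\delta_b\|<1.$$
The pairs with $\|r\|\ge1$ have positive measure. If $\|r\|>1$, then $r\sim-f/\alpha$. If $\|r\|=1$, then $\|r+r^{-1}-2+f/\alpha\|<1$. So $v$ and $f(a,b)$ confine $z_a/z_b$ to at most two $\sim$-classes. This contradicts Lemma 6.3(c). ∎

This already proves the theorem for curves with a point at infinity other than the two circular points. The last two sections handle the remaining curves.

## 7. The points have nearly the same poles

Give $\Omega=\mathcal V\times(0,\infty)$ the probability measure $\nu\times e^{-\tau}d\tau$. For each of the finitely many functions $g=z^*,w^*$ associated with points of $\mathcal B$, put
$$\Phi_g(a)=\{(v,\tau):|g(a)|_v\le\tau^{\ell_v}\}.$$
Regard the indicators of these sets together as a vector $\mathbf x(a)$ in a finite direct sum of copies of $L^2(\Omega)$.

We first arrange that every large subset of $A$ has the same mean of $\mathbf x$, up to $o(1)$. By saturation, some large subset maximises the limiting norm of its mean $\mathbf m$. Pass to this subset. By maximality, all but $o(n)$ points satisfy $\langle\mathbf x(a),\mathbf m\rangle\le\|\mathbf m\|^2+o(1)$. The average of the left side is $\|\mathbf m\|^2$. So, after deleting $o(n)$ points, equality holds up to $o(1)$ for every point. The mean $\mathbf m'$ of any large subset now satisfies
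$$\|\mathbf m'-\mathbf m\|^2=\|\mathbf m'\|^2-\|\mathbf m\|^2+o(1)\le o(1).$$

**Lemma 7.1.** *Let $\Phi=\Phi_g$ and $p(\omega)=\Pr_a(\omega\in\Phi(a))$. Let $\Omega'$ be an internal set of positive measure on which $p$ is bounded away from $0$ and $1$. There is no internal family $\Psi(c)\subset\Omega'$ such that, for almost every $(\omega,a,b)\in\Omega'\times A^2$,*
$$\omega\in\Psi(f(a,b))\iff\omega\in\Phi(a)\cap\Phi(b).$$

*Proof.* Suppose there is. Shrink $\Omega'$ so that $p_0\le p\le p_0^{0.99}$ on it, for a fixed $p_0\in(0,1)$. Restrict all sets to $\Omega'$ and normalise its measure.

Fix $\xi>0$. For any $W\subset\Omega'$, consider the points $a$ for which the measure of $W\cap\Phi(a)$ differs from $\int_Wp$ by more than $\xi$. By our choice of $A$, they do not form a large set. This holds for every sequence of sets $W$, so their proportion is at most $n^{-\delta}$, with a fixed $\delta>0$ independent of $W$.

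Iterating gives the following for each fixed $j$. Apart from a polynomially small proportion of $j$-tuples, the measure of $\Phi(a_1)\cap\dots\cap\Phi(a_j)$ lies between $p_0^{1.01j}$ and $p_0^{0.98j}$.

By $(\ast)$, there is therefore a graph $G$ with $\gg n^2$ edges in a good box such that, for every edge, $\Phi(a)\cap\Phi(b)\cap\Psi(f(a,b))$ has measure at least $p_0^{2.03}$ and $\Psi(f(a,b))$ has measure at most $p_0^{1.95}$.

Take $l=\lceil\sqrt{\log L\log n}\rceil$ independent samples from $\Omega'$. Let $X$ consist of the points $a$ for which $\Phi(a)$ contains all the samples. Let $G'$ consist of the edges of $G\cap X^2$ for which $\Psi(f(a,b))$ also contains them all. Then
$$\mathbb E|G'|\gg p_0^{2.03l}n^2,\qquad \mathbb E|f(G')|\le p_0^{1.95l}|D|.$$
The case $j=50$ gives $\mathbb E(|X|/n)^{50}\le2p_0^{49l}$. So $|X|\le p_0^{0.9l}n$, except with probability at most $2p_0^{4l}$. Lemma 2.2(c) and Jensen's inequality give
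$$p_0^{2.03l}\ll p_0^{4l}+\bigl(Lp_0^{3.75l}\bigr)^{4/7}+Ln^{-1/2}.$$
This is false, because $3.75\cdot4/7>2.03$, $\log L=o(l)$ and $l=o(\log n)$. ∎

Define the *type* of $\beta\in\mathcal B$ to be $(z(\beta),w(\beta),k'_\beta/k_\beta)$.

**Lemma 7.2.** *For almost every $v$, the numbers $\max(1,\|z_a\|)$ and $\max(1,\|w_a\|)$ are almost surely independent of $a$. If either exceeds $1$, the type of the point of $\mathcal B$ that $a$ is near is also almost surely independent of $a$.*

*Proof.* First, almost surely,
$$a\text{ is near a pole }\beta\text{ of }z\ \text{ and }\ \|z_b\|<\|z_a\|
\quad\Longrightarrow\quad\|w^*(b)\|=\|w^*(a)\|,\tag{10}$$
where $w^*$ is associated with $\beta$. Otherwise $f\sim z_aw^*(a)$ or $f\sim-z_aw^*(b)$ on a set of positive measure. Both $z$ and $zw^*$ have nonzero order at $\beta$, by Lemma 6.4. So both alternatives contradict Lemma 6.3(c).

Suppose that $\max(1,\|z_a\|)$ is not almost surely a function of $v$. Then, for a set of $(v,\tau)$ of positive measure with $\tau>1$, both $\|z_a\|>\tau$ and $\|z_b\|<\tau$ have positive probability. Apply (10) between these two sets of points. Since $\|w^*(a)\|\ne1$, the value $w_b$ determines $w(\beta)$. So almost all the points $a$ of the first set use the same $w^*$, and $\|w^*\|$ takes a single value $W_v\ne1$ almost everywhere on both sets.

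By Lemma 6.3(b), $\|w_a-w_b\|=W_v$ for almost every pair of points. Hence, almost surely,
$$\|f(a,b)\|\le\tau W_v\iff\|z_a\|\le\tau\text{ and }\|z_b\|\le\tau.$$
We can represent $W_v$ internally by the median of $|w_a-w_b|_v^{1/\ell_v}$. This contradicts Lemma 7.1.

Thus $Z_v=\max(1,\|z_a\|)$ depends only on $v$. By symmetry, so does $Z'_v=\max(1,\|w_a\|)$. If both exceed $1$, the type is $(\infty,\infty,\log Z'_v/\log Z_v)$.

By symmetry, it remains to treat places with $Z_v>1=Z'_v$. Here $w(\beta)$ is finite. Suppose that two different values $w_0,w_1$ both occur with positive probability, at a set of places of positive measure. On the corresponding pairs,
$$f(a,b)\sim(w_0-w_1)(z_a-z_b).$$
Restrict to an internal set of positive measure. There, $f(a,b)$ confines $z_a-z_b$ to a disc of size $\theta Z_v$, for a fixed $\theta<1$. Lemma 6.1(a) gives $z_a\sim z_{a_0}$ and $\|z_a\|>1$ with positive probability on a large subset. This contradicts Lemma 6.3(a).

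So $v$ determines $w(\beta)$, and hence $w^*$. Lemma 6.3(b) gives
$$\|f(a,b)\|=Z_v\max(\|w^*(a)\|,\|w^*(b)\|)$$
almost surely. Lemma 7.1, now with $g=w^*$, shows that $v$ determines $\|w^*(a)\|$. It therefore determines $k'_\beta/k_\beta=\log\|w^*(a)\|/\log Z_v$. ∎

Let $i_\beta=\max(-k_\beta,-k'_\beta)$. We identify a type $T$ with its set of points, and put
$$E_T=\sum_{\beta\in T}i_\beta\beta,\qquad\lambda_{T,v}(a)=\sum_{\beta\in T}i_\beta\lambda_{\beta,v}(a).$$
By (4), $\lambda_v(a)=\sum_T\lambda_{T,v}(a)+O(e_v)$. Lemma 7.2 gives
$$\mathbb E_{a,b}\int\bigl|\min(\lambda_{T,v}(a),\ell_v)-\min(\lambda_{T,v}(b),\ell_v)\bigr|\,d\mu=o(h).$$
Choose a suitable point $a_*$ by averaging, delete $o(n)$ points, and use (7). We obtain
$$\int\operatorname{err}_v(a)\,d\mu\ll\epsilon h\quad(a\in A),\qquad
\operatorname{err}_v(a):=\sum_T|\lambda_{T,v}(a)-\lambda_{T,v}(a_*)|.\tag{11}$$
The implied constant depends only on $C$.

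## 8. A determinant

Let $C^\circ=\tilde C\setminus\mathcal B$, with coordinate ring $\mathcal O$. For a type $T$, give a local parameter at $\beta\in T$ the degree $-1/i_\beta$. For $g\in\mathcal O$, let $\deg_Tg$ be the largest degree in its Laurent expansions at the points of $T$. Its *leading form* is the tuple of terms of that degree. Make the same definitions on $\mathcal O\otimes\mathcal O$, using double expansions at all pairs of points of $T$.

Call a basis of a finite-dimensional subspace *$T$-adapted* if its leading forms are linearly independent. Any set with independent leading forms extends to an adapted basis, and tensor products of adapted bases are adapted. An element of degree $s$ is a combination of adapted basis elements of degree at most $s$.

Assign each place to a type $T$ that maximises $\lambda_{T,v}(a_*)$, and call the maximum $\Lambda_v$. By (4), the other types contribute $O(e_v)$, so $\int\Lambda_v\,d\mu\gg h$. At a place assigned to $T$, (4) gives
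$$\log|g(a)|_v\le(\deg_Tg)\Lambda_v+O(e_v+\operatorname{err}_v(a))$$
for each fixed $g\in\mathcal O$. Expanding in a tensor product of adapted bases gives the corresponding bound for $g\in\mathcal O\otimes\mathcal O$.

It now suffices to find a number $\Delta\ne0$ with the following property.

$(\ddagger)$ For each type $T$, $\Delta$ is a constant multiple of the determinant of a matrix obtained by evaluating functions of negative total $T$-degree at points of $A$ or of $A^2$. The functions and the constants depend only on $C$.

Indeed, the product formula and (11) would then give
$$0=\int\log|\Delta|_v\,d\mu\le-c\,h+O(\epsilon h+1),$$
where $c>0$ and the implied constant are independent of $\epsilon$. This is a contradiction for our sufficiently small $\epsilon$.

Let $t$ be the number of types. Complex conjugation exchanges $z$ and $w$, and it fixes no type by Lemma 6.4. So $t\ge2$. For sufficiently divisible $M$, put
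$$V=H^0\Bigl(\tilde C,\ M\sum_TE_T/\deg E_T\Bigr).$$
Riemann–Roch gives $\dim V=tM+O(1)$. It also shows that the $i$th smallest degree in a $T$-adapted basis is $(i-(t-1)M)/\deg E_T+O(1)$. So the total degree of this basis is
$$\frac{t(2-t)}{2\deg E_T}M^2+O(M).\tag{12}$$

**Case $t\ge3$.** Fix $M$ for which (12) is negative for every $T$. A nonzero element of $V\otimes\mathbb C$ has boundedly many zeros. So a basis of $V$ has a nonzero evaluation determinant at some points of $A$. This determinant satisfies $(\ddagger)$.

**Case $t=2$.** Let $T_1$ be the type at which $z$ has the larger pole, and let $T_2$ be its conjugate. Put $\theta=k'_\beta/k_\beta$ for $\beta\in T_1$.

We claim that $\theta>-1$. If $\theta<0$, the polar divisor of $w$ is $E_{T_2}$, while $w-w(\beta)$ has at least $|\theta|\deg E_{T_1}$ zeros. The two divisors $E_{T_1},E_{T_2}$ have equal degree, so $\theta\ge-1$. Lemma 6.4 excludes equality. It follows that $f$ has the positive degree $1+\theta$ at every pair of points of $T_1$. By conjugation, the same holds for $T_2$.

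Let $Y$ be the smooth affine curve whose coordinate ring is the integral closure of $\mathbf k[f]$ in $\mathcal O\otimes\mathcal O$. The map $C^\circ\times C^\circ\to Y$ has geometrically integral generic fibre. If $Y$ were not the affine line, it would have a nonconstant morphism to an abelian variety or to $\mathbb G_m$. A morphism from $C^\circ\times C^\circ$ to either group is a sum of morphisms from the factors, by rigidity or by Rosenlicht's lemma on units. Taking a local logarithm would give the impossible identity (1).

Hence $f$ is a polynomial, of some degree $d\ge1$, in a function $g\in\mathcal O\otimes\mathcal O$ whose fibres are integral, with finitely many exceptions. The degree of $g$ at every pair of points of either type is $s=(1+\theta)/d>0$. Its polar divisor is $E\times\tilde C+\tilde C\times E$, where
$$E=\frac{1+\max(\theta,0)}{d}\,(E_{T_1}+E_{T_2}).$$

Put $W_M=H^0(\tilde C,ME)^{\otimes2}$, and let $\tau_M$ be the total degree of an adapted basis of $W_M$. By conjugation, $\tau_M$ is the same for both types. By (12) with $t=2$, we have $\tau_M=O(M^2)$. Averaging over a dyadic range gives arbitrarily large $M$ with $\tau_M-\tau_{M-1}\le O(M)$. Since $\dim W_{M-1}\asymp M^2$, we can fix $M$ such that
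$$\tau_M-\tau_{M-1}-s\dim W_{M-1}<0.\tag{13}$$

For each type $T$, take an adapted basis $H_j^T$ of $W_{M-1}$. The functions $gH_j^T$ have independent leading forms. Extend them by functions $G_1^T,\dots,G_m^T$ to an adapted basis of $W_M$. By (13),
$$\sum_i\deg_TG_i^T<0.$$

Extend scalars to $\mathbb C$, and let $\gamma\in\mathbb C$. Replacing each $gH_j^T$ by $(g-\gamma)H_j^T$ is a change of basis of determinant $1$, because $H_j^T$ has smaller degree than $gH_j^T$. So the $G_i^T$ form a basis of
$$W_M/(g-\gamma)W_{M-1}.$$
Moreover, the determinant of the change between the two bases $G_i^{T_1}$ and $G_i^{T_2}$ of this quotient is a nonzero constant independent of $\gamma$.

The function $g$ takes at most $d|D|$ values on $A^2$, and its exceptional fibres contain $O(n)$ pairs. So some integral fibre $g=\gamma$ contains at least $n^{1/2-o(1)}$ pairs of $A^2$. By Bézout's theorem, an element of $W_M$ vanishing at all these pairs vanishes on the fibre. Comparing polar divisors shows that it belongs to $(g-\gamma)W_{M-1}$. We can therefore choose $m$ of these pairs with
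$$\Delta=\det\bigl(G_i^{T_1}(a_j,b_j)\bigr)\ne0.$$
This is a fixed constant multiple of $\det\bigl(G_i^{T_2}(a_j,b_j)\bigr)$, so it satisfies $(\ddagger)$.

Both cases give a contradiction, and the theorem follows. ∎
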